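# The Burbea branches of rotating vortex patches end in right-angle corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m\ge3$ we prove that the global branch of $m$-fold rotating vortex patches bifurcating from the disc converges, along subsequences, to rotating patches with exactly $m$ corners, each of angle $90^\circ$. This was observed numerically by Wu, Overman and Zabusky in 1984 and conjectured by Hassainia, Masmoudi and Wheeler. Rotating patches with corners were previously known only for $m\ge12$, and for no $m$ were they known to be limits of the branch.

## 1. Introduction

Write $z=x_1+ix_2=re^{i\theta}$. A bounded simply connected Lipschitz domain $D\subset\mathbb R^2$ is a *V-state* with angular velocity $\Omega$ if, for a suitable constant,
$$\Psi(z)=\frac1{2\pi}\int_D\log|z-\zeta|\,dA(\zeta)-\frac\Omega2|z|^2+\mathrm{const}$$
vanishes on $\partial D$. The vorticity $1_D$ then rotates rigidly under the planar Euler equation.

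### Previous results

The range of possible angular velocities is understood. Gómez-Serrano, Park, Shi and Yao [GPSY] proved that a non-circular V-state has $0<\Omega<\frac12$. Fan, Wang and Zhan [FWZ] proved the same for flows in a disc; see also [FWXZ]. A central remaining question is what happens to non-circular V-states at large amplitude.

Following computations of Deem and Zabusky, Burbea [B] found for each $m\ge2$ a branch of $m$-fold V-states bifurcating from the disc; see also [HMV]. For $m=2$ it consists of the Kirchhoff ellipses, which collapse to a segment. For $m\ge3$, the computations of Wu, Overman and Zabusky [WOZ] and the asymptotics of Overman [O] indicated that it ends in a patch with $90^\circ$ corners. This is the analogue for vortex patches of the Stokes conjecture on the wave of greatest height. The best previous results are the following.

* Hassainia, Masmoudi and Wheeler [HMW] continued each branch to a global curve along which $\min_{\partial D}\Psi_r\to0$. They conjectured that patches with $90^\circ$ corners arise as limits along it [HMW, Conjecture 1.3]. Their theorem leaves open that the boundary overhangs, that the patch collapses, or that it forms cusps.
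* Wang, Zhang and Zhou [WZZ] proved that the singular points of a V-state with Lipschitz boundary are right-angle corners.
* Huang, Tong and Zheng [HTZ] constructed V-states with $90^\circ$ corners for $m\ge12$ by a fixed-point method. Their construction does not connect these to the branch.

The conjecture is recorded as open in [HTZ] and [QZ]. We prove it for every $m\ge 3$.

### The result

We use the following theorem.

**Theorem A** ([HMW, Theorem 1.1 and §§2–3]). *For each $m\geq 2$ there is a continuous curve $(D_s,\Omega_s)$, $s\ge0$, of V-states $D_s=\{r<R_s(\theta)\}$ with these properties.*

1. *$R_s$ is analytic, even and $2\pi/m$-periodic, and $\Psi_r>0$ on $\partial D_s$.*
2. *$D_0$ is the unit disc. Near $s=0$ the curve is the local bifurcation curve, on which $R=1+a\cos m\theta+o(a)$ as $a\downarrow0$.*
3. *For $s>0$, we have $R_s'<0$ on $(0,\pi/m)$ and $R_s''(0)<0<R_s''(\pi/m)$.*
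4. *$\min_{\partial D_s}\Psi_r\to0$ as $s\to\infty$.*

Continuity refers to the $C^{3+\alpha}$ norm of the conformal parametrization. In [HMW] the patches have logarithmic capacity one, so $1\le R_s(0)\le4$. We rescale them so that $R_s(0)=1$, which preserves property 4.

**Theorem 1.** *Let $m\ge3$. Every sequence $s_n\to\infty$ has a subsequence along which $\Omega_{s_n}\to\Omega_*\in(0,\frac12)$ and $R_{s_n}\to R_*>0$, uniformly and in $C^1_{\rm loc}(0,2\pi/m)$. Every such limit has the following properties.*

1. *$D_*=\{r<R_*(\theta)\}$ is a V-state with angular velocity $\Omega_*$. The function $R_*$ is $C^1$ on $[0,2\pi/m]$ and analytic on $(0,2\pi/m)$, and $R_*'<0$ on $(0,\pi/m)$.*
2. *$\nabla\Psi_*=0$ at the $m$ tips $e^{2\pi ij/m}$, and $\partial_r\Psi_*>0$ on the rest of $\partial D_*$.*
3. *$R_*'(0\pm)=\mp1$. Thus $D_*$ has exactly $m$ corners, each with interior angle $90^\circ$.*

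For $3\le m\le11$, even the existence of such patches is new. We do not prove that the limit is independent of the subsequence. We neither use nor prove the cat's-eye conjecture [HMW, Conjecture 1.4].

There are two main new ingredients.

* For $m=3,4$, the boundary is a convex curve in the variables $(x_1^2,x_2^2)$ along the whole branch (§3). Kirchhoff ellipses are straight lines in these variables, and we compare the patch with an osculating one.
* For $m\ge5$, we prove that $\Omega>\frac14$, and that this implies a pointwise lower bound for $\Psi_r$ (§4).

Section 5 derives compactness, and §6 identifies the corner. Auxiliary notation is local to each proof.

## 2. Preliminaries

Fix $m\ge3$ and a patch $D=D_s$ with $s>0$. By [GPSY], $0<\Omega<\frac12$. Put
$$\lambda=1-2\Omega,\qquad \varepsilon=2/m,\qquad r_0=R(\pi/m),$$
$$S=\{0<\theta<\pi/m\},\qquad \Gamma=\partial D\cap\overline S .$$
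The arc $\Gamma$ runs from the *tip* $z=1$ to the *trough* $r_0e^{i\pi/m}$. Since $\Delta\Psi=\lambda>0$ in $D$, we have $\Psi<0$ there.

**Higher norms.** On the boundary, $R'=-\Psi_\theta/\Psi_r$. The boundary values of $\nabla\Psi$ are given by a Cauchy integral, which depends analytically on the parametrization in each $C^{k+\alpha}$, $k\geq 1$ ([LP]; see [HMW, §2]). Hence $R'\in C^{k+\alpha}$ is an analytic function of $(R,\Omega)\in C^{k+\alpha}\times\mathbb R$. By induction, the continuity of $s\mapsto R_s$ and the expansion in Theorem A hold in every $C^k$.

**Strip coordinates.** We use logarithmic coordinates, as does [HTZ]. Set
$$x=m\theta,\qquad y=-m\log r,\qquad u=m^2\Psi,\qquad v=u_x .$$
Then $S$ becomes the strip $0<x<\pi$, and $\Delta u=e^{-\varepsilon y}(1_D-2\Omega)$. The arc $\Gamma$ becomes a graph $x=\Theta(y)$, $0\le y\le H$, with $\Theta$ increasing from $0$ to $\pi$. The patch lies on the side $x<\Theta(y)$ and contains $\{y>H\}$.

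The Dirichlet Green function of the strip is
$$G\big((x,y),(x',y')\big)=\frac1\pi\sum_{n\ge1}\frac{\sin nx\,\sin nx'}{n}e^{-n|y-y'|}=\frac1{4\pi}\log\Big(1+\frac{2\sin x\sin x'}{\cosh(y-y')-\cos(x-x')}\Big).$$
The function $v$ vanishes on the sides of the strip and at both ends. Differentiating the equation for $u$ gives
$$v=\int_0^HG\big(\cdot\,,(\Theta(y'),y')\big)\,e^{-\varepsilon y'}dy'.\tag{2.1}$$

**Lemma 2.**

* (a) *$0<\Psi_\theta\le C_mr^2$ in $S$, and $\Psi_\theta$ is superharmonic there.*
* (b) *$\lambda|D\cap S|\ge\int_\Gamma\int_\Gamma G\,d\ell\,d\ell'$, where $d\ell$ is arclength in the $z$-plane.*
* (c) *$\Psi_r\ge\lambda r_0/2$ at the trough.*

*Proof.* (a) Use (2.1), the bound $G\le-\frac1\pi\log(1-e^{-|y-y'|})$, and $\varepsilon<1$.

(b) On $\Gamma$ put $q=|\nabla\Psi|$ and $f=\Psi_\theta/q$. Then (2.1) reads $\int_\Gamma G(p,p')f(p')\,d\ell'=q(p)f(p)$. By the symmetry of $G$ and the divergence theorem,
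$$\iint G\le\frac12\iint G\,\Big(\frac{f(p')}{f(p)}+\frac{f(p)}{f(p')}\Big)=\int_\Gamma q\,d\ell=\lambda|D\cap S|.$$

(c) On the ray $\theta=\pi/m$ inside $D$, part (a) gives $\Psi_{\theta\theta}\le0$. Hence $(r\Psi_r)_r\ge\lambda r$ there. ∎

## 3. The cases $m=3,4$

Define $F$ on $[-1,1]$ by $F(\cos2\theta)=R(\theta)^{-2}$ for $0\le\theta\le\pi/2$. Affine functions $F$ correspond to centred ellipses.

**Proposition 3.** *For $m=3,4$ and every $s>0$, we have $F''<0$ on $J=[\cos(2\pi/m),1]$.*

### 3.1 An inequality for confocal arcs

Let $E$ be the ellipse $x_1^2/A^2+x_2^2/B^2<1$, where $A\ne B$ and either may be the larger. Let
$$p=A\cos t+iB\sin t,\qquad 0\le t\le\pi/2,\qquad c=\cos2t.$$
The points of the first quadrant outside $\overline E$ are $\zeta=A_d\cos\tau+iB_d\sin\tau$ with $d>0$, where
$$A_d=A\cosh\tfrac d2+B\sinh\tfrac d2,\qquad B_d=B\cosh\tfrac d2+A\sinh\tfrac d2 .$$
The area element is a positive function of $d$ times $(1-\beta\cos2\tau)\,d\tau\,\mathrm dd$, where $\beta=(A_d^2-B_d^2)/(A_d^2+B_d^2)$. Put
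$$d_1=d,\qquad d_2=d+2\log\frac{A+B}{|A-B|},\qquad w_j=\cosh(d_j+2i\tau)-c .$$
Writing $\zeta=\frac{A+B}2W+\frac{A-B}{2}W^{-1}$ with $W=e^{d/2+i\tau}$ and factoring gives
$$(\zeta^2-p^2)(\zeta^2-\bar p^2)=\tfrac14(A^2-B^2)^2\,w_1w_2.\tag{3.1}$$
We will need the kernel
$$N(\zeta)=-\partial_c^2\log|w_1w_2|=\operatorname{Re}\,(w_1^{-2}+w_2^{-2}).$$
It changes sign, but it has positive integral over suitable arcs.

**Lemma 4.** *If $d>0$, $0<\tau_1\le \pi/2$ and $B_d\sin\tau_1\le B\sin t$, then*
$$\int_0^{\tau_1}N\,(1-\beta\cos2\tau)\,d\tau>0.$$

Exchanging the two coordinates replaces $w_j$ by $-\bar w_j$ and preserves $N$. So the same inequality holds for arcs $[\tau_2,\pi/2]$ with $A_d\cos\tau_2\le A\cos t$.

*Proof.* Put $\varphi=2t$, $\varphi_1=2\tau_1\in(0,\pi)$ and $c_1=\cos\varphi_1$. We must show that $I_1+I_2>0$, where
$$I_j=\operatorname{Re}\int_0^{\varphi_1}\frac{1-\beta\cos\varphi'}{(\cosh(d_j+i\varphi')-c)^2}\,d\varphi'.$$
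From now on $\zeta$ and $w_j$ are evaluated at $\tau_1$.

*Step 1: an exact formula.* Drop the index $j$, and set
$$h=\cosh d,\qquad X=\operatorname{Re}w=hc_1-c,\qquad \rho=|w|,$$
$$\mu=h-cc_1,\qquad k=\frac{\sin\varphi\sin\varphi_1}\mu .$$
Then $\rho^2=\mu^2(1-k^2)$. Suppose first that $\sin\varphi\neq0$. The expansion $(\cosh U-c)^{-1}=\frac2{\sin\varphi}\sum_{n\ge1} e^{-nU}\sin n\varphi$ gives
$$\Lambda:=\operatorname{Re}\int_0^{\varphi_1}\frac{d\varphi'}{\cosh(d+i\varphi')-c}=\frac{\operatorname{artanh}k}{\sin\varphi}.$$
With $U=d+i\varphi'$ we have $\cos\varphi'=h\cosh U-\sinh d\,\sinh U$ and
$$\frac{d}{dU}\,\frac{\sinh U}{\cosh U-c}=\frac{\sin^2\varphi}{(\cosh U-c)^2}-\frac c{\cosh U-c}.$$
Therefore
$$I\sin^2\varphi=(c-\beta h)\Lambda+\frac{\sin\varphi_1}{\rho^2}\Big[(1-\beta ch)(c_1-ch)+\beta(h^2-1)\sin^2\varphi\Big].$$
Define $\vartheta=\vartheta(k)$ by $\operatorname{artanh}k=(1-\vartheta)k+\vartheta k/(1-k^2)$. Then $\Lambda=\sin\varphi_1\,[(1-\vartheta)/\mu+\vartheta\mu/\rho^2]$, and substitution gives
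$$I=\frac{\sin\varphi_1}{\rho^2}\Big[(1-\vartheta)(1-\beta c_1)\frac X\mu+\vartheta\,(c_1-\beta)\Big].\tag{3.2}$$
By continuity, (3.2) also holds when $\sin\varphi=0$.

The function $\vartheta=\frac13-\sum_{l\ge1}\big(\frac1{2l+1}-\frac1{2l+3}\big)k^{2l}$ is positive and decreasing on $[0,1)$. Moreover
$$\frac\vartheta{1-\vartheta}\le\frac{\sqrt{1-k^2}}2=\frac\rho{2\mu}.$$
Indeed, with $k=\tanh a$ this says $a(2\cosh a+1)\le2\sinh a+\frac12\sinh2a$, which holds coefficient by coefficient. Put
$$\alpha_j=\frac{X_j}{\rho_j},\qquad g=\max\Big\{0,\frac{\beta-c_1}{1-\beta c_1}\Big\}.$$
Then (3.2) gives
$$I_j\ge(1-\beta c_1)\sin\varphi_1\cdot\frac{1-\vartheta_j}{\mu_j}\cdot\frac{\alpha_j-g/2}{\rho_j}.$$
Since $h_2>h_1$, the factor $(1-\vartheta_j)/\mu_j$ is larger for $j=1$. It therefore suffices to prove
$$\alpha_1>\frac g2\qquad\text{and}\qquad\frac{\alpha_1-g/2}{\rho_1}+\frac{\alpha_2-g/2}{\rho_2}>0.\tag{3.3}$$

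*Step 2: three geometric facts.*

(i) *$\alpha_1>0$ and $g\le\alpha_1^2$.* Let $n=A/B$ and $T=\tan\tau_1$. The hypothesis says $\sin t\ge(\cosh\frac d2+n\sinh\frac d2)\sin\tau_1$. Hence
$$X_1=h_1-1-2h_1\sin^2\tau_1+2\sin^2t\ \ge\ 2n\sinh d\,\sin^2\tau_1=nT\operatorname{Im}w_1 .$$
So $\alpha_1>0$ and $\alpha_1^2\ge n^2T^2/(1+n^2T^2)$.

Next, $(\beta-c_1)/(1-\beta c_1)=(\gamma-1)/(\gamma+1)$ with $\gamma=T^2A_d^2/B_d^2$. Let $b=B^2/B_d^2$, so that $\sin^2\tau_1\le b<1$. Since $A_d^2-B_d^2=A^2-B^2$,
$$\sin^2\tau_1\Big(\frac{A_d^2}{B_d^2}-n^2+1\Big)=\sin^2\tau_1\,\big(1+(1-n^2)(1-b)\big)\le b(2-b)\le1 .$$
This is the inequality $\gamma\le1+n^2T^2$. Thus $g\le n^2T^2/(2+n^2T^2)\le\alpha_1^2$.

(ii) *$\alpha_1+\alpha_2\ge0$.* We have $\operatorname{Im}\zeta\le\operatorname{Im}p$ and $\operatorname{Re}\zeta\ge\operatorname{Re}p$. By (3.1), $\operatorname{Im}(w_1w_2)$ is a positive multiple of
$$\operatorname{Im}\zeta^2\,(\operatorname{Re}\zeta^2-\operatorname{Re}p^2)\ge0.$$
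Both $w_j$ lie in the upper half-plane, so $\arg w_1+\arg w_2\le\pi$.

(iii) *$\rho_2(1+\alpha_2)\ge\rho_1(1+\alpha_1)$.* Indeed, $\partial_h(\rho+X)=\mu/\rho+c_1\ge0$.

*Step 3.* Fact (i) gives the first inequality in (3.3). It also gives the second when $\alpha_2\ge g/2$. If $\alpha_2<g/2$, multiply the sum in (3.3) by $\rho_1(1+\alpha_1)$. By (iii), the result is at least
$$\sum_{j=1}^2(\alpha_j-\tfrac g2)(1+\alpha_j)=(\alpha_1+\alpha_2)(1-\tfrac g2)+(\alpha_1^2-g)+\alpha_2^2 .$$
This is positive by (i) and (ii). ∎

### 3.2 Proof of Proposition 3

Since $R$ is even, $F\in C^2(J)$ depends continuously on $R\in C^4$. The functions $\cos4\theta=2\cos^22\theta-1$ and $\cos3\theta=4a^{3/2}-3a^{1/2}$, where $a=\cos^2\theta$, have positive second derivative with respect to $\cos2\theta$. So the proposition holds for small $s$.

If it fails, then at the first bad value of $s$ we have $F''\le0$ on $J$ and $F''(\sigma_0)=0$ for some $\sigma_0\in J$. Let $p\in\Gamma$ be the corresponding point. It is not the trough, because $R''(\pi/m)>0$. By Theorem A(3), $F'(\sigma_0)<0$.

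*Step 1: $F$ is concave on $[-1,1]$.* With $f=R^{-2}$, concavity means $f''\le2f'\cot2\theta$. For $\pi/m<\theta<\pi/2$ put $\theta^*=2\pi/m-\theta\in(0,\pi/m)$. Since $m\le4$, we have $2\theta^*\ge\pi-2\theta$, so $\cot2\theta^*\le-\cot2\theta$. Also $f'(\theta^*)=-f'(\theta)\ge0$. Hence
$$f''(\theta)=f''(\theta^*)\le2f'(\theta^*)\cot2\theta^*\le2f'(\theta)\cot2\theta .$$

The tangent line to $F$ at $\sigma_0$ therefore defines an ellipse $E$ with $A>B$ and $p\in\partial E$. If $Q$ denotes the first quadrant, then $E\cap Q\subset D$. The set $(D\setminus E)\cap Q$ has positive area, because $R'(\pi/m)=0$ while the polar radius of $E$ has nonzero derivative there.

*Step 2: a representation of $\Psi$ on $\partial E$.* The Laplacian of $\Psi(|x_1|,x_2)$ has the singular part $2\partial_1\Psi(0,x_2)\,dx_2$ on the vertical axis. For $m=4$ it vanishes by symmetry. For $m=3$ it is nonnegative, by Lemma 2(a) and reflection in $\theta=\pi/3$, and it decays like $|x_2|^{-4}$.

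Let $\nu$ be area measure on $(D\setminus E)\cap Q$, plus $\partial_1\Psi(0,x_2)\,dx_2$ on the positive vertical axis. By Liouville's theorem, $\Psi(|x_1|,x_2)+\frac\Omega2|z|^2$ is, up to a constant, the potential of $1_E$ and of the four reflections of $\nu$.

On $\overline E$, the potential of $1_E$ is affine in $(x_1^2,x_2^2)$, and so is $|z|^2$. Thus (3.1) gives, at the point of $\partial E\cap \overline Q$ with parameter $c$,
$$\Psi=(\text{affine in }c)+\frac1{2\pi}\int\log|w_1w_2|\,d\nu.\tag{3.4}$$
On the vertical axis, $w_j=-\cosh d_j-c$ is real and $|w_j|\ge1+c$. This remains true inside $E$, where $d<0$.

*Step 3: $\int N\,d\nu=0$.* Let $c_0>-1$ be the parameter of $p$. Evaluate $w_j$ and $N$ at $c_0$, and put $\delta=c-c_0$. The polar radii of $D$ and $E$ differ by $O(|\cos2\theta-\sigma_0|^3)$. Hence the left side of (3.4) is $O(|\delta|^3)$.

On the support of $\nu$, only $w_1$ can be small, and only near $p$. There $|w_1|\asymp|\zeta-p||\zeta-\bar p|$ by (3.1). Whether or not $p$ is the tip, $|w_1|<\eta$ implies $|\cos2\theta-\sigma_0|\le C\eta$. So $\nu\{|w_1|<\eta\}=O(\eta^3)$, and $|w_1|^{-2}$ is $\nu$-integrable.

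Expand $\log|w_j-\delta|$ to second order in $\delta$.

* Where $|w_j|\ge2|\delta|$, the remainder is $O(|\delta/w_j|^3)$. Its integral is $o(\delta^2)$ by dominated convergence.
* Where $|w_1|<2|\delta|$, the first and second order terms are $O(\delta^2|w_1|^{-2})$ and contribute $o(\delta^2)$. The logarithms are bounded in $L^4(dA)$, so they contribute $O(|\delta|^{9/4})$ by Hölder's inequality.

Thus the right side of (3.4) is an affine function minus $\frac{\delta^2}{4\pi}\int N\,d\nu$, up to $o(\delta^2)$. This proves the claim.

*Step 4: $\int N\,d\nu>0$.* The axis contributes a nonnegative amount, because the $w_j$ are real there.

In the variables $a=x_1^2$, $b=x_2^2$, the set $D\cap Q$ is $\{\mathcal F<1\}$, where
$$\mathcal F(a,b)=(a+b)\,F\Big(\frac{a-b}{a+b}\Big).$$
This function is concave, positive and homogeneous of degree one. It is therefore increasing in each variable.

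Each confocal quarter-ellipse with $d>0$ is a segment in the $(a,b)$-plane. By concavity, its part outside $D$ is connected. By monotonicity, that part contains the point $\tau=t$. So its part inside $D$ consists of at most two arcs, $[0,\tau_1)$ and $(\tau_2,\pi/2]$, with $\tau_1\le t\le\tau_2$.

On the first arc $x_1>\operatorname{Re}p$, so monotonicity forces $x_2<\operatorname{Im}p$. Likewise $x_1<\operatorname{Re}p$ on the second. Lemma 4 applies to each nonempty arc. Integrating in $d$ proves the claim, which contradicts Step 3. ∎

### 3.3 The patch does not collapse

**Lemma 5.** *For $m=3,4$, we have $\inf_{s}r_0>0$.*

*Proof.* Steps 1 and 4 above show that $\mathcal F$ is increasing in each variable, now for every $s>0$. So $\Gamma$ is a decreasing graph $x_2=Y(x_1)\le r_0$.

Suppose that $r_0\to0$ along a sequence. A subsequence of the measures $1_D/|D|$ converges weakly to an $m$-fold symmetric probability measure. The limit consists of a possible atom at $0$ and a nonincreasing density $g$ on each of the $m$ segments from $0$ to the tips. Let $U$ be its convolution with $\log|\cdot|$.

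Fix $\xi\in(0,1]$. Near $x_1=\xi$ the densities $Y/|D|$ are uniformly bounded, so the logarithmic singularity is uniformly integrable. The potentials of $1_D/|D|$ at the points $\xi+iY(\xi)$ therefore converge to $U(\xi)$. On $\Gamma$ these potentials are affine in $|z|^2$. Hence $U(\xi)=a+b\xi^2$ on $(0,1]$ for some constants $a,b$.

By upper semicontinuity $U(0)\ge a$. In particular there is no atom, and
$$b\xi^2\ge U(\xi)-U(0)=\int_0^1g(t)\log|1-(\xi/t)^m|\,dt .$$
Let $\Phi(T)=\int_0^T\log|1-t^{-m}|\,dt$. The integrand changes sign once, from positive to negative, at a point of $(0,1)$. Also $\Phi(\infty)=\pi\cot(\pi/m)>0$. So $\Phi\ge0$, and $\Phi(T)\ge\Phi(\infty)$ for $T\ge1$.

Writing $g$ as a positive combination of functions $1_{(0,L)}$, we get $b\xi^2\ge\pi\cot(\pi/m)\,\xi g(\xi)$. Letting $\xi\to0$ gives $g\equiv0$, a contradiction. ∎

## 4. The cases $m\ge5$

### 4.1 A lower bound for the angular velocity

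**Proposition 6.** *If $m\ge5$, then $\Omega>\frac14$.*

*Proof.* For $d\ge0$ let $\operatorname{Cl}(x,d)=\sum_{n\ge1}n^{-2}e^{-nd}\sin nx$. This is odd in $x$ and nonnegative on $[0,\pi]$. Its maximum occurs where $2\cos x=e^{-d}$. Differentiating the maximum in $d$, and using $2\arcsin(a/2)\le a+(\frac\pi3-1)a^3$ on $[0,1]$, gives
$$\max_x\operatorname{Cl}(x,d)=\int_0^{e^{-d}}\frac{2\arcsin(a/2)}a\,da\le c_0e^{-d},\qquad c_0=1.016.\tag{4.1}$$

Use the height $t=H-y$ above the trough as a variable, and regard $\Theta$ as a decreasing function of $t$. Expand the equation for $u$ in a cosine series. Since $u$ vanishes at the trough and at the point $(\xi,t)\in\Gamma$, we obtain
$$\lambda\,\frac{e^{\varepsilon t}-1}{\varepsilon^2}=\int_0^Hb(t')e^{\varepsilon t'}dt',\tag{4.2}$$
where, with $\Theta=\Theta(t')$,
$$b(t')=(t-t')_+\Big(1-\frac\Theta\pi\Big)+\frac{\operatorname{Cl}(\Theta+\xi,|t-t'|)+\operatorname{Cl}(\Theta-\xi,|t-t'|)}{2\pi}+\frac{\operatorname{Cl}(\pi-\Theta,t')}\pi .$$

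*Case $H\le\log4$.* Take $t=H$ and $\xi=0$. By (4.1), $b(t')\le H-t'+\frac{c_0}\pi(1+e^{-H})$. By (4.2), $\lambda/\varepsilon$ is the mean of $b$ with the increasing weight $e^{\varepsilon t'}$. Therefore
$$\lambda\le\varepsilon\Big(\frac H2+\frac{c_0}\pi(1+e^{-H})\Big)\le\frac25\Big(\log2+\frac{5c_0}{4\pi}\Big)<0.44 .$$

*Case $H>\log4$.* Take $t=\log4$. For $t'>t$ we have $\Theta<\xi$, so $\operatorname{Cl}(\Theta-\xi,\cdot)\le0$ and
$$b(t')\le\frac{3c_0}{4\pi}e^{-(t'-t)}.$$
For $t'<t$, the middle term of $b$ has $\xi$-derivative $-G\le0$, so we may replace $\xi$ by $0$. With $Z=e^{t'+ix}$, this gives
$$b(t')\le\frac1\pi\int_\Theta^\pi\log\Big|\frac{Z-4}{Z+1}\Big|\,dx\le M(t'):=\frac1\pi\int_0^\pi\log^+\Big|\frac{Z-4}{Z+1}\Big|\,dx .$$
The function $M$ is convex on $[0,t]$, being the circular mean of a subharmonic function.

On $|Z|=1$ the logarithm is nonnegative, so $M(0)=t$. On $|Z|=4$ it is positive on an interval $(x_0,\pi]$, so
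$$\pi M(t)=\operatorname{Cl}(x_0,0)+\operatorname{Cl}(\pi-x_0,t)\le\tfrac54c_0.$$
Hence $b(t')\le t-t'+\frac{5c_0}{4\pi}\frac{t'}t$ for $t'<t$.

Insert these nonnegative bounds in (4.2). For each $t'\ge0$, the weight $\varepsilon^2e^{\varepsilon t'}/(e^{\varepsilon t}-1)$ has logarithmic $\varepsilon$-derivative at least $1/\varepsilon-t>0$. So it suffices to take $\varepsilon=2/5$. Then
$$e^{\varepsilon t}=1.74110\ldots,\qquad P:=\frac{e^{\varepsilon t}-1}{\varepsilon^2}=4.6318\ldots,$$
and
$$\lambda P\le\Big(P-\frac t\varepsilon\Big)+\frac{5c_0}{4\pi}\Big(\frac{e^{\varepsilon t}}\varepsilon-\frac Pt\Big)+\frac{3c_0}{4\pi}\,\frac{e^{\varepsilon t}}{1-\varepsilon}<1.17+0.41+0.71<\frac P2 .$$
In both cases $\lambda<\frac12$. ∎

### 4.2 The boundary does not overhang

**Proposition 7.** *If $m\ge5$, then at every point $re^{i\theta}\in\Gamma$ other than the tip,*
$$\frac{\Psi_r}r\ \ge\ \frac{\Psi\big(e^{i\min\{\theta,\;\pi/(2m)\}}\big)}{1-r^2}.$$

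A related comparison with the tip, through a monotone difference quotient, appears in [HTZ].

*Proof.* Let the point be $(\xi,h)$ in strip coordinates. By continuity we may assume $\xi<\pi$. Put $\omega=-u_y(\xi,h)>0$. The assertion is
$$\frac{e^{\varepsilon h}-1}\varepsilon\,\omega\ge\tfrac12\,u\big(\min\{\xi,\tfrac\pi2\},0\big).\tag{4.3}$$
On the line $x=\xi$, integrate $yu_{yy}$ over $(0,h)$ and $u_{yy}$ over $(h,\infty)$. This gives
$$h\omega=\int_0^\xi v(x,0)\,dx+2\Omega\int_0^hye^{-\varepsilon y}dy+\int_0^hy\,v_x(\xi,y)\,dy,\tag{4.4}$$
$$\omega=\frac\lambda\varepsilon e^{-\varepsilon h}-\int_h^\infty v_x(\xi,y)\,dy.\tag{4.5}$$
We insert (2.1) in both identities. Fubini's theorem applies because $\Gamma$ crosses $x=\xi$ transversally. The kernel of $-v_x$ is
$$k(\Theta,d)=-\frac1\pi\sum_{n\ge1}\cos n\xi\,\sin n\Theta\;e^{-n|d|}=\frac{\sin\Theta}{2\pi}\,\frac a{a^2+b^2},$$
where
$$a=\cos\Theta-\cos\xi\cosh d,\qquad b=\sin\xi\sinh|d|.$$
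For a source point $\zeta=(\Theta,y')$ write
$$T(\zeta)=\int_0^\xi G((x,0),\zeta)\,dx,\qquad K(\zeta)=\int_0^hy\,k(\Theta,y-y')\,dy,\qquad L(\zeta)=\int_h^\infty k(\Theta,y-y')\,dy.$$
The terms containing $v$ in (4.4) equal $\int_\Gamma(T-K)e^{-\varepsilon y'}dy'$. The term containing $v$ in (4.5) equals $\int_\Gamma Le^{-\varepsilon y'}dy'$.

**Case $\xi\le\pi/2$.** For $\Theta>\xi$ we have $a<0$, so $K\le0$.

In the strip $0<\Theta<\xi$, the double layer potential $K$ is bounded and harmonic, and it vanishes at $\Theta=0$. In this strip
$$k\le\frac1{4\pi}\,\frac{\sin(\xi-\Theta)}{\cosh d-\cos(\xi-\Theta)},$$
and the right side tends to half a Dirac mass as $\Theta\uparrow\xi$. So $\limsup K\le y'_+/2$ at $\Theta=\xi$.

The function $T+y'_+$ is harmonic in this strip, because the two kinks at $y'=0$ cancel. The maximum principle gives $K\le\frac12(T+y'_+)$. Now (4.4) and Proposition 6 give
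$$h\omega\ge\tfrac12u(\xi,0)+(2\Omega-\tfrac12)\int_0^hye^{-\varepsilon y}dy\ge\tfrac12u(\xi,0).$$
This implies (4.3).

**Case $\xi>\pi/2$.** Put $\chi=\xi/\pi$ and $\gamma=\chi-2\Omega$. For $d>0$ define
$$\kappa(\Theta,d)=\int_d^\infty k(\Theta,\cdot),\qquad\kappa(d)=\kappa(\xi,d).$$

*Step 1: four properties of the kernel.*

(i) *$\kappa>0$, $\chi-\kappa(d)\ge3\kappa(0)$, and $e^{d/2}\kappa(d)$ is nonincreasing.* We have
$$k(\xi,d)=\frac{|\sin2\xi|}{4\pi(\cosh d-\cos2\xi)},\qquad \kappa(0)=\frac\chi2-\frac14\le\frac\chi4 .$$
Moreover
$$\frac{\kappa(d)}{k(\xi,d)}\le\int_d^\infty\frac{\cosh d+1}{\cosh l+1}\,dl=1+e^{-d}\le2 .$$

(ii) *$k(\Theta,d)\le k(\xi,d)$ for $\Theta\ge\xi$.* Since $a$ decreases with $\Theta$, it suffices to show that, while $a>0$,
$$\partial_\Theta\log k=\cot\Theta+\frac{\sin\Theta}a\,\frac{a^2-b^2}{a^2+b^2}\le0 .$$
This is clear if $a\le b$. Otherwise $b<a\le|\cos\xi|(\cosh d-1)$, which gives $|\tan\xi|<\tanh\frac d2<\sinh d$. Then
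$$a>b>\frac{\sin^2\xi}{|\cos\xi|}\ge\frac{\sin^2\Theta}{|\cos\Theta|},$$
and the inequality follows.

(iii) *$\kappa(\Theta,d)\ge(\Theta/\xi)\kappa(d)$ for $\Theta\le\xi$.* Summing the series gives
$$2\pi\,\partial_\Theta\kappa(\Theta,d)=1-\sinh d\;\frac{\cosh d\,\sin^2\xi+a|\cos\xi|}{a^2+b^2}.$$
Here $a\ge|\cos\xi|(\cosh d-1)$, so $b^2|\cos\xi|\le2a\cosh d\,\sin^2\xi$. Hence the fraction decreases with $a$. So $\kappa(\cdot,d)$ is concave on $[0,\xi]$, and it vanishes at $0$.

(iv) Let $f(x)=x/\pi-1_{\{x>\xi\}}$. Termwise integration gives, for $\Theta\neq\xi$ and $y'\ge0$,
$$\int_{\mathbb R}k(\Theta,\cdot)=f(\Theta),\qquad\int_0^\infty y\,k(\Theta,y-y')\,dy=y'f(\Theta)+\int_0^\pi f(x)\,G((x,0),\zeta)\,dx .$$

*Step 2: two lower bounds for $\omega$.* Define $\eta(d)=\Theta(h-d)/\xi$ for $0\le d\le h$, and $\eta(d)=0$ for $d>h$. This function is nonincreasing, with values in $[0,1]$.

At the points of $\Gamma$ with $y'=h-d<h$ we have $k>0$. Properties (iii) and (iv) give
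$$L\ge\eta(d)\kappa(d),\qquad K\le(h-d)\chi\eta(d)-h\eta(d)\kappa(d)+\int_0^\xi\frac x\pi\,G((x,0),\zeta)\,dx .$$
At the points with $y'>h$, properties (ii) and (iv) give
$$L\ge-(1-\chi)-\kappa(y'-h),\qquad\int_h^HKe^{-\varepsilon y'}dy'\le e^{-\varepsilon h}\int_0^hy\,\kappa(h-y)\,dy .$$
Set
$$V=\int_0^\xi\Big(1-\frac x\pi\Big)v(x,0)\,dx\ge\tfrac12u(\tfrac\pi2,0),\qquad Z=\int_0^h(h-l)e^{\varepsilon l}dl=\frac{e^{\varepsilon h}-1-\varepsilon h}{\varepsilon^2}.$$
Insert these bounds in (4.4) and (4.5), and use $e^{\varepsilon l}\ge1\ge e^{-\varepsilon l}$. With $\eta$ and $\kappa$ evaluated at $l$, we obtain
$$e^{\varepsilon h}(h\omega-V)\ge-\gamma Z+\int_0^h\big[(h-l)(\chi-\kappa)(1-\eta)+l\eta\kappa\big]e^{\varepsilon l}dl,$$
$$e^{\varepsilon h}\omega\ge\frac\gamma\varepsilon-\int_0^\infty(1-\eta)\kappa\,e^{-\varepsilon l}dl .$$

*Step 3: eliminating $\Omega$.* Add $\varepsilon Z$ times the second inequality to the first. Then $\gamma$ cancels, and $h+\varepsilon Z=(e^{\varepsilon h}-1)/\varepsilon$. So (4.3) follows from
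$$\int_0^h\big[(h-l)(\chi-\kappa)(1-\eta)+l\eta\kappa\big]e^{\varepsilon l}dl\ \ge\ \varepsilon Z\int_0^\infty(1-\eta)\kappa\,e^{-\varepsilon l}dl.\tag{4.6}$$
Both sides are affine in $\eta$. Since $\eta$ is nonincreasing, it suffices to treat $\eta=1_{[0,d]}$ with $0\le d\le h$.

Put $j=h-d$ and $Z_d=\int_d^h(h-l)e^{\varepsilon l}dl\ge j^2/2$. By (i), the left side of (4.6) is at least $\kappa(d)(3Z_d+d^2/2)$. By (i) and $\varepsilon\le\frac12$, the right side is at most
$$\frac\varepsilon{\varepsilon+1/2}\,\kappa(d)Ze^{-\varepsilon d}\le\frac{\kappa(d)}2\Big(Z_d+jd+\frac{d^2}2\Big).$$
The difference is at least $\frac14\kappa(d)(5j^2-2jd+d^2)\ge0$. ∎

## 5. Passing to the limit

Let $m\ge3$ and $s_n\to\infty$, and write $R_n,\Omega_n,\Psi_n,\Gamma_n$ for the corresponding objects. By Helly's theorem we may assume that $R_n\to R$ pointwise and $\Omega_n\to\Omega\in[0,\frac12]$.

From now on $D=\{r<R(\theta)\}$, $\lambda$ and $\Psi$ refer to the limit. The indicator functions converge in $L^1$ and are uniformly bounded, so $\Psi_n\to\Psi$ in $C^1_{\rm loc}$. Thus $\Psi$ vanishes at every limit point of the arcs $\Gamma_n$.

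*Step 1: $R(0+)=1$.* Suppose that $\rho=R(0+)<1$. Then every point of $(\rho,1]$ is a limit point of the arcs, so $\Psi$ vanishes there. Up to a null set, $D$ lies in $\{r\le\rho\}$. Hence $\Psi$ is analytic on the real ray $(\rho,\infty)$ and vanishes identically on it.

At infinity, $\Psi=\frac{|D|}{2\pi}\log r-\frac\Omega2r^2+O(1)$. This forces $|D|=\Omega=0$, contradicting Lemma 5 if $m\le4$ and Proposition 6 if $m\ge5$.

*Step 2: $\lambda>0$.* By Step 1, for large $n$ the arc $\Gamma_n$ has a piece of length bounded below inside a fixed compact subset of $S$. Apply Lemma 2(b).

*Step 3: $\Psi_\theta>0$ in $S$.* The function $\Psi_\theta$ is nonnegative and superharmonic in $S$. If it is not positive, it vanishes identically. Then $D$ is the unit disc up to a null set, by Step 1, and $\Psi=\lambda(r^2-1)/4$. All limit points of the arcs then lie on the unit circle, where $\Psi_r=\lambda/2>0$. This contradicts Theorem A(4).

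*Step 4: on $(0,\pi/m]$, the function $R$ is positive and locally Lipschitz, and $\Psi_r>0$ on its graph.* Fix $\theta_0\in(0,\pi/m)$.

Suppose $m\ge5$. By Step 3, $\Psi(e^{i\theta})>0$ for $0<\theta\le\pi/m$. So Proposition 7 gives $\partial_r\Psi_n\ge c(\theta_0)\,r$ on $\Gamma_n\cap\{\theta\ge\theta_0\}$ for large $n$, with $c(\theta_0)>0$. By Lemma 2(a),
$$|(\log R_n)'|=\frac{\partial_\theta\Psi_n}{r\,\partial_r\Psi_n}\le C(\theta_0)\qquad\text{on }[\theta_0,\pi/m].$$
Together with Step 1, this proves the claim.

Suppose $m\le4$. The functions $F_n$ are concave, decreasing and uniformly bounded on $J$, by Proposition 3 and Lemma 5. They are therefore uniformly Lipschitz away from the endpoint $1$. So $|R_n'|\le C(\theta_0)$ on $[\theta_0,\pi/m]$. In the limit, $\Psi_r\ge\Psi_\theta/C(\theta_0)>0$ on the graph for $\theta_0\le\theta<\pi/m$. At the trough, $\Psi_r>0$ by Lemma 2(c) and Step 2.

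*Step 5: consequences.* The limit $R$ is continuous and positive. Since the $R_n$ are monotone on $[0,\pi/m]$, they converge uniformly.

By the implicit function theorem, $R$ is $C^1$ on $(0,2\pi/m)$ with $R'=-\Psi_\theta/\Psi_r$. The same formula gives convergence in $C^1_{\rm loc}$, and $R'<0$ on $(0,\pi/m)$. The boundary is analytic wherever $\nabla\Psi\ne0$, by the local regularity theory for free boundaries [KNS]; see [WZZ, §2].

By Theorem A(4), $\Psi_r$ vanishes somewhere on $\Gamma$. By Step 4, this can happen only at the tip. With the reflection symmetry, $\nabla\Psi(1)=0$. In particular
$$\Omega=\frac1{2\pi}\int_D\operatorname{Re}\frac1{1-\zeta}\,dA(\zeta)\ge\frac{|D|}{4\pi}>0 .$$
Together with Step 2, this gives $0<\Omega<\frac12$. It remains to show that $R'(\theta)\to-1$ as $\theta\downarrow0$.

## 6. The corner

In strip coordinates the tip is the origin. The limit $u$ is even in $x$, has locally bounded Laplacian, and satisfies $u(0)=0$ and $\nabla u(0)=0$. Also $u\le0$ in $D$, and (2.1) still holds.

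We use a standard expansion; compare [KS]. For small $\rho$ there is a number $\Lambda(\rho)$ such that
$$|\nabla u(x,y)-\Lambda(\rho)\,(x,-y)|\le C\rho\qquad\text{for }|(x,y)|\le\rho.\tag{6.1}$$
To see this, subtract from $u$ the Newtonian potential of $1_{B_{2\rho}}\Delta u$, whose gradient is $O(\rho)$. The remainder is harmonic and even in $x$ on $B_{2\rho}$. Its gradient at $0$ is $O(\rho)$, its Hessian at $0$ is diagonal and trace-free, and its third derivatives on $B_\rho$ are $O(1/\rho)$. Taylor's formula gives (6.1).

Let $P_\rho=(\rho/2,-\rho/2)$. Its distance to a point $\zeta\in\Gamma$ is comparable to $\rho+|\zeta|$. By (6.1), (2.1) and the formula for $G$,
$$\frac{\Lambda(\rho)}2+O(1)=\frac{v(P_\rho)}\rho\asymp\int_0^H\frac{\sin\Theta(y)}{\rho^2+\Theta(y)^2+y^2}\,dy .$$
So either $\Lambda(\rho)\to+\infty$ as $\rho\to0$, or $\Lambda$ is bounded and
$$\int_0^H\frac{\sin\Theta(y)}{\Theta(y)^2+y^2}\,dy<\infty.\tag{6.2}$$

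*The second alternative is impossible.* In that case (6.1) gives $|\nabla u(P)|\le C|P|$. Along a sequence $\rho\to0$, the functions $\rho^{-2}u(\rho\,\cdot)$ converge in $C^1_{\rm loc}$ to some $u_0$. We may also assume that $\Theta(\rho y)/\rho$ converges pointwise to a nondecreasing function $\Theta_0(y)\in[0,\infty]$. Then
$$\Delta u_0=1_{\{y>0,\ |x|<\Theta_0(y)\}}-2\Omega .$$

On a compact subset of $\{x>0\}$, the Laplacian of $\rho^{-1}v(\rho\,\cdot)$ has mass at most
$$C\int_0^{C\rho}\frac{\sin\Theta}{\Theta^2+y^2}\,dy,$$
which tends to zero by (6.2). So $\partial_xu_0$ is harmonic and nonnegative in $\{x>0\}$, and it vanishes on $x=0$. Hence
$$u_0=\tfrac12bx^2+f(y),\qquad b\ge0,\qquad f(0)=f'(0)=0.$$
In particular $\Delta u_0$ is independent of $x$, so $\Theta_0\in\{0,\infty\}$ almost everywhere. There are two cases.

* $\Theta_0=0$ on an interval $(0,l)$. Then $f=0$ there, so $b=-2\Omega<0$, a contradiction.
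* $\Theta_0=\infty$ on $(0,\infty)$. Then $u_0\le0$ in $\{y>0\}$, which forces $b=0$. But then $f=\lambda y^2/2>0$ for $y>0$, again a contradiction.

*Conclusion.* Therefore $\Lambda(\rho)\to+\infty$. Let $(x,y)\in\Gamma$ and $\rho=|(x,y)|$. Integrating (6.1) gives
$$0=u(x,y)=\tfrac12\Lambda(\rho)(x^2-y^2)+O(\rho^2).$$
So $y/x\to1$ as $\rho\to0$. By (6.1) again,
$$-\frac{R'}R=\frac{dy}{dx}=-\frac{u_x}{u_y}=\frac{\Lambda(\rho)x+O(\rho)}{\Lambda(\rho)y+O(\rho)}\longrightarrow1 .$$
Thus $R\in C^1[0,2\pi/m]$ and $R'(0\pm)=\mp1$. The domain $D$ is Lipschitz and $\Psi=0$ on $\partial D$, so $D$ is a V-state, with a right angle at each tip. This completes the proof of Theorem 1. ∎
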